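\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=32mm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\GG}{\mathcal{G}}

\begin{document}

\title{Contractibility, Islands and the Clustered Hadwiger Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The clustered relaxation of the Hadwiger Conjecture asks for a colouring of each graph with no $K_t$-minor in which the monochromatic components have size bounded in terms of $t$. Wood obtained such colourings from lists of size $\lceil\frac{7t-3}{2}\rceil$. Dujmovi\'c, Esperet, Morin and Wood showed that $t-1$ colours suffice when all the lists are equal. This paper proves that arbitrary lists of size $t-1$ suffice, which is best possible. More generally, it proves the 2017 conjecture of Dvo\v{r}\'ak and Norin on small islands, and thereby determines the optimal list size for every minor-closed class. The proof is short, gives explicit bounds, and does not use the Graph Minor Structure Theorem. It combines (1) a reduction to bootstrap percolation due to Dvo\v{r}\'ak and Norin, (2) a new rule for contracting edges while preserving percolation, and (3) an induction that repeatedly contracts long paths into new initial vertices.
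\end{abstract}

\maketitle

\section{Introduction}

Much of the work on colouring minor-closed classes goes back to the following conjecture of Hadwiger \cite{Hadwiger} from 1943\footnote{Graphs are finite and simple, and parallel edges created by a contraction are merged. A \emph{colouring} is any assignment of colours to vertices. It has \emph{clustering} $N$ if every connected monochromatic subgraph has at most $N$ vertices, and it is \emph{proper} if it has clustering $1$. A graph is \emph{$k$-choosable with clustering $N$} if, whenever each vertex is given a list of at least $k$ colours, there is a colouring with clustering $N$ in which each vertex receives a colour from its list.}.

\medskip\noindent\textbf{Hadwiger Conjecture.}
If $K_t$ is not a minor of $G$, then $G$ has a proper colouring with $t-1$ colours.
\medskip

The conjecture holds for $t\leq 6$ \cite{RST}, but counterexamples for large $t$ were recently announced by OpenAI \cite{OpenAIa}. It is now known that $O(t)$ colours suffice \cite{NS}, even for list colouring \cite{OpenAIb}; see \cite{PW} for explicit constants. On the other hand, Steiner \cite{Steiner} showed that proper colourings can require lists of size $(2-o(1))t$.

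Kawarabayashi and Mohar \cite{KM} relaxed the problem by allowing bounded clustering, and proved that lists of size $\lceil\frac{31}{2}t\rceil$ are then enough. Using an announced theorem of Norin and Thomas on large highly connected graphs, Wood \cite{Wood} lowered this bound.

\begin{theorem}[Wood \cite{Wood}]
\label{thm:Wood}
Graphs with no $K_t$-minor are $\lceil\frac{7t-3}{2}\rceil$-choosable with clustering bounded by a function of $t$.
\end{theorem}

For colourings without lists, the number of colours was subsequently reduced to $4t-4$ \cite{EKKOS}, to $3t-3$ \cite{LO}, to $2t-2$ \cite{Norin,HW,DN}, to $t$ \cite{LW}, and finally to $t-1$. The last value cannot be lowered, whatever the clustering \cite{EKKOS}.

\begin{theorem}[Dujmovi\'c, Esperet, Morin and Wood \cite{DEMW}]
\label{thm:DEMW}
Graphs with no $K_t$-minor have $(t-1)$-colourings with clustering bounded by a function of $t$.
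\end{theorem}

The proof of Theorem~\ref{thm:DEMW} relies on the Graph Minor Structure Theorem, and it does not treat lists. Dvo\v{r}\'ak and Norin \cite{DN} proved the list version for $t\leq9$. In 2017 they also announced it for all $t$, but to our knowledge no proof has appeared. We prove this common strengthening of Theorems~\ref{thm:Wood} and \ref{thm:DEMW}, with an explicit bound.

\begin{theorem}
\label{thm:Main}
Let $t\geq2$. Every graph with no $K_t$-minor is $(t-1)$-choosable with clustering $N_t$, where $N_t$ is at most a tower of twos of height $O(t)$.
\end{theorem}

Theorem~\ref{thm:Main} is one case of a result about all minor-closed classes. A \emph{$k$-island} in a graph $G$ is a non-empty set $S\subseteq V(G)$ in which each vertex has fewer than $k$ neighbours outside $S$. Islands were introduced by Esperet and Ochem \cite{EO}. Small islands play the role in clustered colouring that vertices of small degree play in proper colouring. Let $F_{k,m}$ be the graph consisting of an $m$-vertex path and $k-1$ further vertices, which are pairwise non-adjacent and are each adjacent to the whole path. Let $\GG_{k,m}$ be the class of graphs with no $K_{k,m}$-minor and no $F_{k,m}$-minor. For large $m$, neither $K_{k,m}$ nor $F_{k,m}$ has a small $k$-island. Dvo\v{r}\'ak and Norin \cite{DN} conjectured that these are the only obstructions in a minor-closed class, and proved this for classes of bounded treewidth. Our principal result is their conjecture in full.

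\begin{theorem}
\label{thm:Islands}
For all $k,m\in\mathbb{Z}^+$ there is an integer $N$ such that every non-empty graph in $\GG_{k,m}$ has a $k$-island with at most $N$ vertices.
\end{theorem}

\begin{corollary}
\label{cor:Char}
The following are equivalent for every minor-closed class $\GG$ and every $k\in\mathbb{Z}^+$:
\begin{enumerate}
\item[(a)] for some $m$, neither $K_{k,m}$ nor $F_{k,m}$ is in $\GG$;
\item[(b)] for some $N$, every non-empty graph in $\GG$ has a $k$-island with at most $N$ vertices;
\item[(c)] for some $N$, every graph in $\GG$ is $k$-choosable with clustering $N$.
\end{enumerate}
\end{corollary}

The closest earlier result for these classes is the general theorem of \cite{DEMW}, which says that (a) implies (c) in the case that all the lists are equal.

The proof of Theorem~\ref{thm:Islands} has three parts. The first, in Section~\ref{sec:List}, is the reduction of Dvo\v{r}\'ak and Norin \cite{DN} from islands to a lower bound on the size of percolating sets. The other two are new and establish this lower bound in Section~\ref{sec:Contract}. We show that any vertex outside a percolating set can be eliminated, by a deletion or a contraction, without stopping the percolation. We then use long paths of contractible edges to increase the number of neighbours that every remaining vertex has in the percolating set. Only the following two classical results are used without proof.

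\begin{theorem}[Mader \cite{Mader}]
\label{thm:Mader}
Every non-empty graph with no $K_h$-minor has a vertex of degree at most $2^h$.
\end{theorem}

\begin{theorem}[Alon, Seymour and Thomas \cite{AST}]
\label{thm:AST}
Every $n$-vertex graph with no $K_h$-minor has a set of at most $h^{3/2}n^{1/2}$ vertices whose deletion leaves no component with more than $\frac23n$ vertices.
\end{theorem}

\section{List Colouring}
\label{sec:List}

Fix $k,m\in\mathbb{Z}^+$ and let $h:=k+m$. Since $K_{k,m}$ is a subgraph of $K_h$, no graph in $\GG_{k,m}$ has a $K_h$-minor. The arguments in this section follow \cite{EO,DN}, and are included for completeness. We begin with the link between islands and colourings.

\begin{lemma}
\label{lem:Colour}
If every non-empty induced subgraph of $G$ has a $k$-island with at most $N$ vertices, then $G$ is $k$-choosable with clustering $N$.
\end{lemma}

\begin{proof}
Use induction on $|V(G)|$, the empty graph being trivial. Let $S$ be a $k$-island in $G$ with $|S|\leq N$, and colour $G-S$ by induction. Give each $v\in S$ a colour from its list that appears on none of its at most $k-1$ neighbours outside $S$. Every connected monochromatic subgraph now lies in $G[S]$ or in $G-S$, and so has at most $N$ vertices.
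\end{proof}

A set $X\subseteq V(G)$ \emph{percolates} in $G$ if $V(G)$ can be obtained from $X$ by repeatedly adding a vertex that has at least $k$ neighbours in the current set. This process is known as \emph{bootstrap percolation} with threshold $k$. Theorem~\ref{thm:Perc} below provides an integer $c=c(k,m)\geq1$ such that $|V(G)|\leq c|X|$ whenever $X$ percolates in a graph $G\in\GG_{k,m}$.

\begin{proof}[Proof of Theorem~\ref{thm:Islands}]
Let $N:=36h^3c^2$, and let $G\in\GG_{k,m}$ have $n\geq1$ vertices. We split $G$ recursively, in the manner of Lipton and Tarjan \cite{LT}. Start with $X:=\emptyset$. While $G-X$ has a component $C$ with $s>N$ vertices, apply Theorem~\ref{thm:AST} to $C$, add the resulting set to $X$, and charge $h^{3/2}s^{-1/2}$ to each vertex of $C$. At the end, every component of $G-X$ has at most $N$ vertices, and $|X|$ is at most the total charge. The components in which a given vertex is charged, listed from last to first, have more than $N,\frac32N,(\frac32)^2N,\dots$ vertices. So the charge on each vertex is at most
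\[
h^{3/2}N^{-1/2}\sum_{i\geq0}\left(\tfrac23\right)^{i/2}<6h^{3/2}N^{-1/2}=\frac1c .
\]
Hence $c|X|<n$.

Starting from $X$, add vertices with at least $k$ neighbours in the current set for as long as possible, and let $X^*$ be the final set. By Theorem~\ref{thm:Perc}, $X^*\neq V(G)$. Let $S$ be the vertex set of a component of $G-X^*$. Then $|S|\leq N$, since $X\subseteq X^*$. For each $v\in S$, the neighbours of $v$ outside $S$ are in $X^*$, and there are fewer than $k$ of them because $v$ was not added. Thus $S$ is a $k$-island.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Contracting a matching of size $t-1$ in $K_{t-1,t}$ gives $K_t$. In $F_{t-1,t}$, match the $t-2$ vertices off the path with the first $t-2$ vertices of the path. Contracting this matching also gives $K_t$. So every graph with no $K_t$-minor is in $\GG_{t-1,t}$, and Theorem~\ref{thm:Islands} and Lemma~\ref{lem:Colour} apply with $N_t:=36(2t-1)^3c(t-1,t)^2$. The size of $c(t-1,t)$ is estimated after the proof of Theorem~\ref{thm:Perc}.
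\end{proof}

\section{Contractibility}
\label{sec:Contract}

It remains to prove the bound on percolating sets that was used in Section~\ref{sec:List}.

\begin{theorem}
\label{thm:Perc}
There is an integer $c=c(k,m)\geq1$ such that if $X$ percolates in a graph $G\in\GG_{k,m}$, then $|V(G)|\leq c|X|$.
\end{theorem}

A \emph{schedule} for $(G,X)$ consists of a linear order $\prec$ of $V(G)$ in which the vertices of $X$ come first, together with a choice, for each $v\in V(G)-X$, of exactly $k$ neighbours of $v$ that precede $v$. These are the \emph{parents} of $v$, and $v$ is a \emph{child} of each of them. Vertices in $X$ have no parents. Clearly $X$ percolates in $G$ if and only if $(G,X)$ has a schedule. If a vertex has a child, then its \emph{last child} is its greatest child under $\prec$.

In general, contracting an edge damages a schedule, since a common child of the two endpoints loses a parent. The key observation is that a vertex and its last child have no common child.

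\begin{lemma}
\label{lem:Contract}
Suppose that $X$ percolates in a graph $G$, and that $X\subseteq Y\subseteq V(G)$. Then $G$ has a minor $H$ such that:
\begin{itemize}
\item $V(H)=Y$ and $G[Y]$ is a subgraph of $H$, and
\item $X$ percolates in $H$.
\end{itemize}
\end{lemma}

\begin{proof}
By induction on $|V(G)-Y|$, it suffices to treat the case $V(G)-Y=\{w\}$. Fix a schedule. If $w$ has no child, then take $H:=G-w$. Otherwise let $z$ be the last child of $w$. Neither $w$ nor $z$ is in $X$. Let $H:=G/wz$, where the new vertex is named $z$. Then $V(H)=Y$ and $G[Y]\subseteq H$.

Give the new vertex the position and the parents that $w$ had. Consider any $v\in V(G)-X$ other than $w$ and $z$. If $z$ was a parent of $v$, then $z\prec v$, so $v$ was not a child of $w$. Thus at most one of $w$ and $z$ was a parent of $v$. If one of them was, then $w\prec v$, and we replace that parent by the new vertex. In either case $v$ has $k$ distinct parents, all of which are earlier neighbours of $v$ in $H$. This is a schedule for $(H,X)$.
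\end{proof}

Define
\[
d:=2^h\qquad\text{and}\qquad D:=d+md^{\,k-1}.
\]
By Theorem~\ref{thm:Mader}, the vertices of any graph in $\GG_{k,m}$ can be ordered so that each has at most $d$ later neighbours. In particular, such a graph has a proper $(d+1)$-colouring. The next lemma and its proof are standard; see \cite{EKKOS,OOW}.

\begin{lemma}
\label{lem:Count}
If $G\in\GG_{k,m}$ and $Y\subseteq V(G)$, then at most $D|Y|$ vertices in $V(G)-Y$ have at least $k$ neighbours in $Y$.
\end{lemma}

\begin{proof}
For each such vertex $w$, choose a set $Q_w$ of $k$ neighbours of $w$ in $Y$. Start with $H:=G[Y]$ and consider these vertices $w$ in turn. If two vertices in $Q_w$ are currently non-adjacent in $H$, then add an edge between one such pair, and say that $w$ is \emph{used}. Contracting each used vertex into one endpoint of its edge shows that the final graph $H$ is a minor of $G$. So $Y$ has an order in which each vertex has at most $d$ later neighbours in $H$. Hence $H$ has at most $d|Y|$ edges and at most $d^{\,k-1}|Y|$ cliques of size $k$. The first bound shows that at most $d|Y|$ vertices are used. If $w$ is not used, then $Q_w$ is a clique in $H$. Each clique equals $Q_w$ for fewer than $m$ vertices $w$, since $K_{k,m}$ is not a subgraph of $G$. So at most $md^{\,k-1}|Y|$ of the vertices $w$ are not used.
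\end{proof}

Given a schedule for $(G,X)$, a \emph{chain} is a path $(v_1,\dots,v_\ell)$ in $G-X$, with $\ell\geq1$, such that $v_{i+1}$ is a child of $v_i$ for each $i<\ell$. It is a \emph{thread} if $v_{i+1}$ is the last child of $v_i$ for each $i<\ell$. Then
\begin{equation}
\label{eqn:One}
\text{no vertex of $G$ has two parents on the same thread.}
\end{equation}
Indeed, if $v_i$ and $v_j$ were parents of $u$ with $i<j$, then $u\preceq v_{i+1}\preceq v_j\prec u$. For $L\in\mathbb{Z}^+$, let
\[
M(L):=(d+2)L(k+1)^L\qquad\text{and}\qquad g(L):=M(L)\,(D+1)^{M(L)}.
\]
Lemma~\ref{lem:Threads} below finds many $L$-vertex threads whenever $|V(G)|>g(L)|X|$.

\begin{proof}[Proof of Theorem~\ref{thm:Perc}]
Let $c_k:=D+1$, and for $j=k-1,\dots,0$ let
\[
L_j:=m(2Dc_{j+1}+1)\qquad\text{and}\qquad c_j:=g(L_j).
\]
We prove the following statement for $j=k,k-1,\dots,0$ in turn. The theorem is the case $j=0$, with $c:=c_0$.
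\begin{enumerate}
\item[(S$_j$)] If $X$ percolates in $G\in\GG_{k,m}$, and every vertex in $V(G)-X$ has at least $j$ neighbours in $X$, then $|V(G)|\leq c_j|X|$.
\end{enumerate}
Note that these $j$ neighbours are not required to be parents.

Lemma~\ref{lem:Count} with $Y=X$ gives (S$_k$). Now let $j<k$, assume (S$_{j+1}$), and suppose that $(G,X)$ is a counterexample to (S$_j$). Let $x:=|X|$. Since $G$ is non-empty and $k\geq1$, we have $x\geq1$. By Lemma~\ref{lem:Threads}, there are an induced subgraph $G'$ of $G$ containing $X$, a schedule for $(G',X)$, and disjoint threads $P_1,\dots,P_x$ of this schedule, each with $L_j$ vertices, such that no edge joins two of them. Let $R$ be the set of vertices of $G'$ that lie outside $X\cup V(P_1)\cup\dots\cup V(P_x)$ and have a neighbour on some $P_i$. We estimate $|X\cup R|$ using two different minors of $G'$.

\textbf{Upper bound:}
Let $G''$ be obtained from $G'$ by contracting each $P_i$ to a vertex $p_i$, and let $X':=X\cup\{p_1,\dots,p_x\}$. Put $X'$ first and keep the order of the other vertices. For each vertex in $V(G'')-X'$, replace any parent on $P_i$ by $p_i$. By \eqref{eqn:One}, its $k$ parents remain distinct. Thus $X'$ percolates in $G''$.

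Let $H$ be the minor of $G''$ given by Lemma~\ref{lem:Contract} for the percolating set $X'$ and $Y:=X'\cup R$. Then $H\in\GG_{k,m}$ and $X'$ percolates in $H$. In $G''[Y]$, each vertex in $R$ has at least $j$ neighbours in $X$, and is also adjacent to some $p_i$. Since $G''[Y]\subseteq H$, every vertex in $V(H)-X'$ has at least $j+1$ neighbours in $X'$. By (S$_{j+1}$),
\begin{equation}
\label{eqn:Upper}
|X\cup R|\leq|V(H)|\leq c_{j+1}|X'|=2c_{j+1}x.
\end{equation}

\textbf{Lower bound:}
Return to $G'$, and divide each $P_i$ into $2Dc_{j+1}+1$ disjoint $m$-vertex subpaths, called \emph{segments}. By \eqref{eqn:One}, each vertex of $P_i$ has at least $k-1$ parents outside $P_i$. These parents are in $X\cup R$, since no edge joins two of the threads. Suppose that at most $k-1$ vertices in $X\cup R$ have a neighbour in some given segment. Then there are exactly $k-1$ such vertices, and each is adjacent to the whole segment. So $F_{k,m}$ is a subgraph of $G'$, which is impossible.

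Hence, when every segment in $G'$ is contracted to a single vertex, each of the new vertices has at least $k$ neighbours in $X\cup R$. Applying Lemma~\ref{lem:Count} to this minor, and then \eqref{eqn:Upper}, we obtain
\[
(2Dc_{j+1}+1)x\leq D|X\cup R|\leq2Dc_{j+1}x.
\]
This is false since $x\geq1$. Therefore (S$_j$) holds.
\end{proof}

To estimate $c$, write $a:=c_{j+1}$. Then $a\geq D+1\geq d+2\geq\max\{6,m,k+1\}$. So $L_j\leq2a^3$ and $M(L_j)\leq2a^{2a^3+4}$, which gives
\[
c_j\leq(2a)^{M(L_j)}\leq2^{2^{a^5}}.
\]
For $k=t-1$ and $m=t$, the recursion starts at $c_k=2^{O(t^2)}$ and has $t-1$ steps. Thus $c(t-1,t)$, and with it $N_t$, is at most a tower of twos of height $O(t)$.

\begin{lemma}
\label{lem:Threads}
Let $L\in\mathbb{Z}^+$. Suppose that $X$ percolates in $G\in\GG_{k,m}$, and that $|V(G)|>g(L)|X|$. Then there are an induced subgraph $G'$ of $G$ containing $X$, a schedule for $(G',X)$, and $|X|$ threads of this schedule, such that:
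\begin{itemize}
\item each of these threads has $L$ vertices, and
\item they are pairwise disjoint, and no edge of $G'$ joins two of them.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x:=|X|$ and $M:=M(L)$, and fix a schedule for $(G,X)$. As before, $x\geq1$.

We first show that there are $x$ disjoint $M$-vertex chains. Suppose not. Let $X_0$ consist of $X$ and the vertices in a maximal family of disjoint $M$-vertex chains. Then $|X_0|\leq(M+1)x$, and every $M$-vertex chain meets $X_0$. For $i\geq1$, let $X_i$ consist of $X_{i-1}$ and all vertices with at least $k$ neighbours in $X_{i-1}$. By Lemma~\ref{lem:Count}, $|X_i|\leq(D+1)^i|X_0|$. Each vertex outside $X_i$ has a parent outside $X_{i-1}$. So a vertex outside $X_{M-1}$ would be the end of an $M$-vertex chain avoiding $X_0$. Hence $V(G)=X_{M-1}$, and
\[
|V(G)|\leq(D+1)^{M-1}(M+1)x\leq g(L)x,
\]
contrary to assumption.

Choose $x$ disjoint $M$-vertex chains, and let $Z$ be the set of their final vertices. Let $U$ be the set of all vertices that lie on some chain (of any length) ending in $Z$. Then $|U|\geq Mx$. Let $G':=G[X\cup U]$. Every parent of a vertex in $U$ is in $X\cup U$, so the schedule restricts to a schedule for $(G',X)$. From now on, children, last children and threads refer to this restricted schedule. By the definition of $U$, every vertex in $U-Z$ has a child.

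Let $T$ be the digraph with vertex set $U$ that has an arc from each vertex with a child to its last child. The threads are exactly the directed paths in $T$. Each vertex of $T$ has out-degree at most $1$ and in-degree at most $k$, and every arc goes forward in $\prec$. Thus each component of $T$ is a tree directed towards a root, and each root is in $Z$.

Take a maximal family of disjoint $L$-vertex threads. Say it has $q$ members, and let $T'$ be obtained from $T$ by deleting their $Lq$ vertices. The root of a component of $T'$ either is in $Z$ or has an arc in $T$ to a deleted vertex. So $T'$ has at most $x+kLq$ components. By maximality, $T'$ has no directed path on $L$ vertices. So each component of $T'$ has at most $\sum_{i=0}^{L-2}k^i\leq(k+1)^{L-1}$ vertices. Therefore
\[
(d+2)L(k+1)^Lx=Mx\leq|U|\leq Lq+(x+kLq)(k+1)^{L-1}\leq(x+q)L(k+1)^L,
\]
which gives $q\geq(d+1)x$.

Contract each of the $q$ threads to a vertex, and delete all the other vertices of $G'$. The resulting minor is in $\GG_{k,m}$, and so has a proper $(d+1)$-colouring. Some colour class has at least $x$ vertices, and any $x$ of them correspond to threads with the required properties.
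\end{proof}

We finish this section by showing that both excluded minors are necessary, using the list assignments of Dvo\v{r}\'ak and Norin \cite{DN}. Given $k$ and $N$, let $m$ be sufficiently large. In $K_{k,m}$, give the $k$ vertices on the small side pairwise disjoint lists of size $k$. For each set $A$ containing one colour from each of these lists, give the list $A$ to $kN$ vertices on the large side. In any colouring from the lists, the colours on the small side form such a set $A$. One of them appears on $N$ vertices with list $A$, which yields a monochromatic star on $N+1$ vertices.

In $F_{k,m}$, give the $k-1$ vertices off the path pairwise disjoint lists of size $k$, and let $0$ be a new colour. For each set $A$ containing one colour from each of these lists, give the list $A\cup\{0\}$ to all the vertices of $kN$ disjoint $(N+1)$-vertex subpaths. Suppose that a colouring from the lists has clustering $N$, and let $A$ be the set of colours used off the path. Each colour in $A$ appears fewer than $N$ times on the path. So one of the subpaths with list $A\cup\{0\}$ is coloured entirely with $0$, a contradiction. In both graphs, any remaining vertices receive arbitrary lists of size $k$.

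Thus (c) implies (a) in Corollary~\ref{cor:Char}. Since (a) implies (b) by Theorem~\ref{thm:Islands}, and (b) implies (c) by Lemma~\ref{lem:Colour}, the corollary is proved.

\section{Final Remarks}

For a single excluded minor $H$, Corollary~\ref{cor:Char} gives a formula. Let $\tau(H)$ be the minimum number of vertices whose deletion from $H$ leaves no edge. Let $\lambda(H)$ be the minimum number of vertices whose deletion leaves a disjoint union of paths.

\begin{corollary}
For every graph $H$ with at least one edge, the least $k$ such that the graphs with no $H$-minor are $k$-choosable with bounded clustering is
\[
\max\{\tau(H),\lambda(H)+1\}.
\]
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:Char}, we need the least $k$ such that $H$ is a minor of both $K_{k,m}$ and $F_{k,m}$ for some $m$. Neither $\tau$ nor $\lambda$ increases under taking minors, and $\tau(K_{k,m})\leq k$ and $\lambda(F_{k,m})\leq k-1$. So it is necessary that $\tau(H)\leq k$ and $\lambda(H)\leq k-1$. Conversely, suppose that these inequalities hold, and let $m:=|V(H)|+k$. Contracting a matching in $K_{k,m}$ gives a $k$-clique completely joined to $|V(H)|$ further vertices. Contracting a matching in $F_{k,m}$ gives a $(k-1)$-clique completely joined to a path on $|V(H)|+1$ vertices. Both graphs contain $H$ as a subgraph.
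\end{proof}

For example, graphs with no $K_{s,t}$-minor are $(s+1)$-choosable with bounded clustering, since $\lambda(K_{s,t})\leq\tau(K_{s,t})\leq s$. The corresponding statement without lists is proved in \cite{DEMW}.

\smallskip
The list size in Theorem~\ref{thm:Main} is optimal, but we have no reason to think that the clustering is. With $2t-2$ colours and no lists, van den Heuvel and Wood \cite{HW} obtain clustering $\lceil\frac{t-2}{2}\rceil$ for $t\geq4$. Our proof loses two exponentials in each application of Lemma~\ref{lem:Threads}, and it leaves the following question open.

\medskip\noindent\textbf{Question.}
Is there a polynomial $p$ such that, for all $t\geq2$, every non-empty graph with no $K_t$-minor has a $(t-1)$-island with at most $p(t)$ vertices?

\end{document}
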